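\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Sl}{\mathbb{S}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{defi}{Definition}

\title{Hydrodynamic limit and drift for a six-vertex growth process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A. Borodin and A. Bufetov introduced an irreversible Markov chain that preserves the six-vertex model on a torus. They asked whether it extends to the plane, and conjectured that its height function has a non-trivial drift. We study this $(2+1)$-dimensional growth model for all weights with $c\ge\max(a,b)$. We construct it in the plane and prove that the rescaled height converges, for all times, to the viscosity solution of a Hamilton-Jacobi equation whose Hamiltonian is neither convex nor concave. We also prove the drift conjecture for these weights: the speed is strictly monotone in one component of the slope, and among non-extremal slopes it vanishes only on a curve. Updates have unbounded range. The main tool for dealing with them is a version of the space-time locality discovered by Lerouvillois and Toninelli for the Borodin-Ferrari dynamics.
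\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the Markov chain on six-vertex configurations constructed by Borodin and Bufetov in \cite{BB}. It is irreversible, yet it preserves the Gibbs measures on the torus. In terms of height functions it is a $(2+1)$-dimensional growth model, related to the dimer dynamics of \cite{BF,T}. Unlike those, its stationary measures have no determinantal description away from the free-fermion point. Two problems were left open in \cite{BB}: to extend the chain to the whole plane so that it preserves translation invariant Gibbs measures, and to show that the height has a non-trivial drift. Both are part of a larger question, namely whether the rescaled height converges to the viscosity solution of
\begin{equation}\label{eq:intro}
\partial_t u=v(\nabla u)
\end{equation}
for some speed function $v$.

When a growth model has the so-called envelope property, such a limit follows from subadditivity, and $v$ is convex or concave \cite{Sep00,Rez02}. For two-sided updates with local constraints, Rezakhanlou \cite{Rez01} obtained the limit in one dimension and, in higher dimension, a possibly random Hamiltonian along subsequences. Complete results with non-convex $v$ were later obtained for domino shuffling \cite{Z}, the Gates-Westcott model \cite{Ler} and the Borodin-Ferrari dynamics \cite{LegT,LT}. These three models are determinantal and their speed is explicit. The same is true of the domino dynamics, whose speed was computed in \cite{CFT}. On the six-vertex side, the closest work is by Nicoletti and Petrov \cite{NP}. For a different dynamics, and for the one-parameter family of KPZ states of the stochastic six-vertex model, they constructed the process in the plane and computed its current. Their hydrodynamic equation is heuristic. To our knowledge, no hydrodynamic limit has been proved for either six-vertex dynamics.

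We answer the three questions above for the Borodin-Bufetov dynamics whenever the weights satisfy
\begin{equation}\label{eq:A}
c\ge\max(a,b).
\end{equation}
This range contains square ice, all free-fermion weights and the whole antiferroelectric phase. It is the range where the dynamics is monotone, and we make no claim outside it.

The obstacle is that a single update can change the height along an arbitrarily long segment. Information therefore travels at a speed that depends on the local gradients, and we cannot control these out of equilibrium. Lerouvillois and Toninelli \cite{LT} met the same obstacle for the Borodin-Ferrari dynamics. Their idea was to prescribe the height on a compact \emph{space-time} set, rather than at a fixed time. The domain of dependence then no longer depends on the configuration, and the viscosity inequalities follow by comparison with affine solutions on that set. Our proof is built on this idea. In \cite{LT} the height moves in one direction only and the domain of dependence is deterministic. Here the height moves both up and down, and the domain is random, but it is determined by the Poisson clocks alone (Proposition \ref{prop:loc}).

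Two further arguments replace exact solvability. First, we obtain the affine solutions, and the continuity of $v$, by coupling stationary processes. Second, we show that a column of the lattice quickly forgets its past once the history of the column on its left is given. Combined with space-time locality, this yields strict monotonicity of $v$, and hence the drift conjecture.

\smallskip
{\bf Organization of the article.} Section \ref{sec:model} contains the definitions and the theorems. In Section \ref{sec:micro} we prove the locality statements and construct the process in the plane. Section \ref{sec:stat} deals with the stationary states. The hydrodynamic limit is proved in Section \ref{sec:ident}, up to a comparison argument given in the Appendix, and the drift is studied in Section \ref{sec:drift}.

\section{The model and the main results}\label{sec:model}

The weights $a,b,c>0$ satisfy \eqref{eq:A} throughout, and all constants may depend on them. We write $|x|=|x_1|+|x_2|$, $B_n(x)=x+\{-n,\dots,n\}^2$ and $B_n=B_n(0)$.

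\subsection{Height function and Gibbs measures}

Let $\Omega$ be the set of functions $h:\Z^2\to\Z$ such that $h(x)\equiv x_1+x_2 \pmod 2$ and $|h(x)-h(y)|=1$ for nearest neighbors $x,y$. These are the height functions of the six-vertex model, whose vertices correspond to the unit squares of $\Z^2$. A horizontal (resp. vertical) \emph{run of length $m$} is a sequence of $m$ consecutive horizontal (resp. vertical) edges along which $h$ is monotone.

A unit square has weight $a$ if $h$ varies along its diagonal parallel to $e_1+e_2$, weight $b$ if $h$ varies along the other diagonal, and weight $c$ otherwise. The first two cases exclude each other. For $k\in\Z^2$ with $|k_i|<N$ and $k_i\equiv N\pmod 2$, let $\Omega_{N,k}$ be the set of $h\in\Omega$ with $h(x+Ne_i)=h(x)+k_i$ for all $x$ and $i$. The weight of $h\in\Omega_{N,k}$ is
\begin{equation}\label{eq:w}
w(h)=\prod_{x\in(\Z/N\Z)^2}c\,\Big(\frac ac\Big)^{|h(x+e_1+e_2)-h(x)|/2}\Big(\frac bc\Big)^{|h(x+e_1)-h(x+e_2)|/2}.
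\end{equation}
The Gibbs measure $\pi_{N,k}$ is the probability measure proportional to $w$ on $\{h\in\Omega_{N,k}:h(0)=0\}$. Six general weights reduce to this case, both for the measure and for the dynamics, by setting $a=\sqrt{a_1a_2}$, $b=\sqrt{b_1b_2}$, $c=\sqrt{c_1c_2}$.

\subsection{The Borodin-Bufetov dynamics}

Let $x\in\Z^2$ and $\eps\in\{+,-\}$. The move $(x,\eps)$ is \emph{allowed} for $h$ if
\[
h(x-e_1)=h(x+e_2)=h(x-e_2)=h(x)+\eps .
\]
It adds $2\eps$ to the height at every site $x+je_1$, $j\ge0$, such that $h(x+je_1)=h(x)-\eps j$. Thus $x$ is flipped, and the sites on its right are pushed as far as necessary. The result is in $\Omega$, because the Lipschitz property forces the two vertical neighbors of each modified site $y$ to have height $h(y)+\eps$. An allowed move has rate
\begin{equation}\label{eq:rate}
r_\eps(x,h)=g_a\big(\eps[h(x-e_1-e_2)-h(x)]\big)\,g_b\big(\eps[h(x-e_1+e_2)-h(x)]\big),
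\end{equation}
where $g_s(2)=c/s$ and $g_s(0)=s/c$. We set $r_\eps(x,h)=0$ if the move is not allowed. The rate is the factor by which the move multiplies the weight of the two squares containing both $x$ and $x-e_1$. Its possible values are $a/b$, $b/a$, $\Lambda$ and $1/\Lambda$, where
\[
\Lambda:=c^2/(ab)\ge\max(a/b,b/a).
\]
Up to exchanging the two axes, this is the dynamics of \cite[Sec. 3]{BB}. On $\Omega_{N,k}$ each move is performed together with its periodic copies. We will use \cite[Th. 5]{BB}: \emph{$\pi_{N,k}$ is stationary for the resulting chain on height functions modulo constants.}

Let $W$ be a Poisson process of unit intensity on $\Z^2\times(0,\infty)\times\{+,-\}\times[0,\Lambda]$. Its points are called \emph{rings}. Each site rings at rate $\lambda:=2\Lambda$, and almost surely no two rings are simultaneous. At a ring $(x,t,\eps,U)$, the move $(x,\eps)$ is performed if $U\le r_\eps(x,h)$, where $h$ is the current height function. In this case the ring is \emph{accepted}. Let $H^{(n)}(x,t;h,W)$ be the height obtained from $h$ by using only the rings in $B_n$.

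For $\delta\in(0,1)$, define
\[
K_\delta(h,x):=\sup_{m\ge0}\big[\,|h(x)-h(x-me_1)|-(1-\delta)m\,\big].
\]
Let $\Omega_*$ be the set of $h\in\Omega$ for which there are $\delta$ and $C$ with $K_\delta(h,x)\le C(1+|x|)^{1/4}$ for all $x$.

\subsection{Slopes and speed}

Let $\Sl:=(-1,1)\times[-1,1]$. For $\rho\in\Sl$, let $\G(\rho)$ be the set of weak limit points of $\pi_{N,k}$ as $N\to\infty$ and $k/N\to\rho$. It is non-empty by compactness. Its elements are translation invariant gradient Gibbs measures of slope $\rho$.

\begin{theorem}\label{th:plane}
For almost every $W$ and every $h\in\Omega_*$, the sequence $H^{(n)}(\cdot,\cdot;h,W)$ is eventually constant on each bounded subset of $\Z^2\times[0,\infty)$. Its limit $H(\cdot,\cdot;h,W)$ defines a Markov process on $\Omega_*$. For every $\rho\in\Sl$, every $\pi\in\G(\rho)$ is supported on $\Omega_*$ and is stationary for $H(\cdot,t)-H(0,t)$.
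\end{theorem}

In the stationary chain on the torus, the mean height grows linearly in time at rate
\begin{equation}\label{eq:J}
J_{N,k}=2\sum_{\eps=\pm}\eps\sum_{j\ge0}\pi_{N,k}\big[r_\eps(-je_1,h)\,\mathbf 1\{h(-je_1)=h(0)+\eps j\}\big].
\end{equation}
This is the drift that Borodin and Bufetov conjectured to be non-trivial.

\begin{theorem}\label{th:speed}
There is a continuous function $v:\Sl\to\R$ such that $J_{N,k}\to v(\rho)$ whenever $N\to\infty$ and $k/N\to\rho\in\Sl$. Moreover:
\begin{enumerate}
\item $v(-\rho)=-v(\rho)$ and $v(\rho_1,\pm1)=0$;
\item there is a constant $C$ such that, for $\rho_1\le0$,
\[
\frac{(1-|\rho_2|)^4}{C(1+\rho_1)}-C\le v(\rho)\le\frac{C}{1+\rho_1};
\]
\item if $|\rho_2|<1$, then $\rho_1\mapsto v(\rho_1,\rho_2)$ is strictly decreasing.
\end{enumerate}
Consequently, for each $\rho_2\in(-1,1)$ the drift vanishes for exactly one value of $\rho_1$. If $a=b$, this value is $0$.
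\end{theorem}

\subsection{The hydrodynamic limit}

\begin{theorem}\label{th:hydro}
Let $\delta\in(0,1)$, $f:\R^2\to\R$ and $h_L\in\Omega_*$ be such that, for every $R>0$,
\begin{equation}\label{eq:init}
\sup_{|x|\le R}\Big|\frac1Lh_L(\lfloor Lx\rfloor)-f(x)\Big|\to0,\qquad
\frac1L\max_{|x|\le RL}K_\delta(h_L,x)\to0
\end{equation}
as $L\to\infty$. Then, for almost every $W$ and all $R,T>0$,
\[
\sup_{|x|\le R,\ t\le T}\Big|\frac1LH(\lfloor Lx\rfloor,Lt;h_L,W)-u(x,t)\Big|\underset{L\to\infty}{\longrightarrow}0,
\]
where $u$ is the viscosity solution of \eqref{eq:intro} with $u(\cdot,0)=f$.
\end{theorem}

\begin{rem}\label{rem:visc}
Condition \eqref{eq:init} implies that $f$ is Lipschitz, with gradient in $\Sl_\delta:=[-1+\delta,1-\delta]\times[-1,1]$. Every such $f$ can occur: round $Lf(x/L)$ down to an integer of the correct parity. To define $u$, compose $v$ with the orthogonal projection onto $\Sl_\delta$. This gives a bounded, uniformly continuous Hamiltonian on $\R^2$. The corresponding equation has a unique uniformly continuous viscosity solution and satisfies the comparison principle \cite{CL,Bar}. Comparing $u$ with its translates shows that $u$ is Lipschitz in $(x,t)$ and that $\nabla u\in\Sl_\delta$ almost everywhere, at all times. Thus only the values of $v$ on $\Sl_\delta$ matter.
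\end{rem}

\begin{rem}
The function $v$ is odd and unbounded, so it is neither convex nor concave. Its divergence as $|\rho_1|\to1$ is the reason for keeping the initial slopes away from these two sides of the square.
\end{rem}

\section{Properties of the microscopic dynamics}\label{sec:micro}

\subsection{The local rule and monotonicity}

A long push can be described one site at a time. Set $\tilde H(x,t)=H(x,t^-)+2\eps$ if there is an accepted ring of sign $\eps$ at $(x,t)$, and $\tilde H(x,t)=H(x,t^-)$ otherwise. Then the dynamics reads
\begin{equation}\label{eq:rule}
H(x,t)=\operatorname{median}\big\{H(x-e_1,t)-1,\ \tilde H(x,t),\ H(x-e_1,t)+1\big\}.
\end{equation}

\begin{defi}
Let $t\mapsto H(\cdot,t)$ be a path in $\Omega$ whose coordinates are right-continuous step functions with jumps $\pm2$. We call it a \emph{solution on} $A\subset\Z^2$ if \eqref{eq:rule} holds for $x\in A$ at all times after the initial one.
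\end{defi}

The process $H^{(n)}$ is a solution on $B_n$. The chain on the torus, driven by the rings of $W$ in a fundamental domain, is a solution on that domain. Adding an even constant to a solution gives a solution. Put $\mathcal N:=\{\pm e_2,\,-e_1,\,-e_1\pm e_2\}$.

\begin{lem}\label{lem:mono}
Let $H,H'$ satisfy \eqref{eq:rule} at $(x,t)$, with $H(x,t^-)\le H'(x,t^-)$ and $H(x-e_1,t)\le H'(x-e_1,t)$. If there is a ring at $(x,t)$, assume also that $H\le H'$ on $x+\mathcal N$ at time $t^-$. Then $H(x,t)\le H'(x,t)$.
\end{lem}

\begin{proof}
The median is monotone, so it suffices to show that $\tilde H(x,t)\le\tilde H'(x,t)$. By parity, this is clear unless $H(x,t^-)=H'(x,t^-)$ and there is a ring at $(x,t)$. In that case, if $(x,+)$ is allowed for $H$ then it is allowed for $H'$. Its rate for $H'$ is at least as large, since $g_a$ and $g_b$ are non-decreasing by \eqref{eq:A}. For $(x,-)$ the roles of $H$ and $H'$ are exchanged.
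\end{proof}

The following properties of $H^{(n)}$ result from \eqref{eq:rule} and Lemma \ref{lem:mono}, applied ring by ring. They pass to the limit $H$ once it is constructed.
\begin{itemize}
\item \emph{Autonomy.} The evolution in a half-plane $\{x_1\le i\}$ depends only on the initial heights and the rings in that half-plane.
\item \emph{Monotonicity.} If $h\le h'$ in such a half-plane, the order is preserved there at all times.
\end{itemize}

\subsection{Space-time locality}

We now give our counterpart of \cite[Prop. 3.5]{LT}. Fix an integer $\kappa\ge24e^2\lambda$. Given $x\in\Z^2$, integers $1\le m\le n$ and times $0\le s<t\le s+n$, define
\begin{align*}
Q&:=\{y\in\Z^2:\ x_1-m\le y_1\le x_1,\ |y_2-x_2|\le\kappa n\},\\
E&:=\big(Q\times\{s\}\big)\cup\big(\{y\in Q:y_1=x_1-m\}\times[s,t]\big).
\end{align*}
So $E$ consists of the bottom face and the left face of a space-time box.

\begin{prop}[Space-time locality]\label{prop:loc}
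For almost every $W$ there is a finite $C(W)$ such that the following holds for all $x,m,n,s,t$ as above with $n\ge C(W)\log(2+|x|+t)$. If $H$ and $H'$ are any two solutions on $Q$ during $[s,t]$, then
\[
H\le H'\text{ on }E\quad\Longrightarrow\quad H(x,t)\le H'(x,t).
\]
\end{prop}

No assumption is made on the gradients of $H$ or $H'$.

\begin{proof}
Call a space-time point where $H>H'$ a \emph{violation}. Suppose that $(x,t)$ is a violation and that $E$ contains none. We follow violations backwards in time, starting from $(x,t)$.

Given a violation at a site $y\in Q$, let $r$ be the starting time of the maximal interval of violations at $y$ that contains it. Then $r>s$ and $y_1>x_1-m$. By Lemma \ref{lem:mono}, one of two cases occurs:
\begin{enumerate}
\item[(i)] $(y-e_1,r)$ is a violation;
\item[(ii)] there is a ring at $(y,r)$, and a violation at some $y'\in y+\mathcal N$ just before time $r$.
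\end{enumerate}
We continue from this new violation as long as $|y_2-x_2|<\kappa n$. There are at most $m$ steps of type (i), and steps of type (ii) use distinct rings of $Q\times(s,t]$. Hence the path reaches $|y_2-x_2|=\kappa n$. Only steps of type (ii) change the row, each by at most one.

We obtain a sequence of $j=\kappa n$ rings with the following properties. Their times are strictly decreasing and lie in $(\lceil t\rceil-n-1,\lceil t\rceil]$. Their first coordinates are non-increasing and lie in $[x_1-n,x_1]$. The first ring is in row $x_2$, and consecutive rings are at most one row apart. The expected number of such sequences is at most
\[
3^j\binom{n+j}{j}\frac{(2\lambda n)^j}{j!}\le\Big(\frac{24e\lambda}{\kappa}\Big)^j\le e^{-n}.
\]
This bound is summable over the triples $(x,\lceil t\rceil,n)$ with $n\ge5\log(2+|x|+\lceil t\rceil)$. The Borel-Cantelli lemma concludes the proof.
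\end{proof}

\subsection{Bound on temporal height differences}

We compare each row with a Hammersley process, in the spirit of \cite{AD,Sep96,T}. Let $\mathcal L(x,m,t)$ be the maximal length of a sequence of rings in the row of $x$ whose times are strictly increasing in $(0,t]$ and whose first coordinates are non-decreasing in $[x_1-m,x_1]$. Set
\[
Z_\delta(x,t):=\sup_{m\ge0}\big[2\mathcal L(x,m,t)-\delta m\big],\qquad S_\delta:=6e^3\lambda/\delta .
\]

\begin{lem}\label{lem:growth}
For all $n$, $h$, $x$ and $t$,
\begin{equation}\label{eq:growth}
|H^{(n)}(x,t;h,W)-h(x)|\le K_\delta(h,x)+Z_\delta(x,t).
\end{equation}
Moreover,
\begin{equation}\label{eq:Ztail}
\Prob(Z_\delta(x,t)\ge z)\le C_\delta e^{-z/2}\qquad\text{for }z\ge S_\delta t.
\end{equation}
Both bounds also hold on the torus, with $Z_\delta$ computed from the periodized rings.
\end{lem}

\begin{proof}
Let $F(x,t):=\sup_{m\ge 0}[h(x-me_1)-m+2\mathcal L(x,m,t)]$. This function is non-decreasing in $t$ and satisfies $F(x,0)\ge h(x)$ and $F(x,t)\ge F(x-e_1,t)-1$. It increases by at least $2$ at each ring at $x$. Hence every move preserves the inequality $H^{(n)}\le F$. Since $F(x,t)-h(x)\le K_\delta(h,x)+Z_\delta(x,t)$, we get one half of \eqref{eq:growth}. The other half is symmetric.

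Next, $\Prob(\mathcal L(x,m,t)\ge j)\le\binom{m+j}{j}(\lambda t)^j/j!$. This is also true for periodized rings, since rings at different times come from different points of $W$. For $j=\lceil(z+\delta m)/2\rceil$ and $z\ge S_\delta t$, the bound is at most $(3e^2\lambda t/(\delta j))^j\le e^{-j}$. Summing over $m$ gives \eqref{eq:Ztail}.
\end{proof}

By Borel-Cantelli, for each $\delta$ there is almost surely a finite $C=C(\delta,W)$ such that
\begin{equation}\label{eq:Zas}
Z_\delta(x,t)\le S_\delta t+C\log(2+|x|+t)\qquad\text{for all }x,t.
\end{equation}

\subsection{Weak locality and construction of the process}

Locality with respect to the initial condition alone requires a bound on horizontal runs.

\begin{lem}[Weak locality]\label{lem:weak}
Let $\ell,R$ be positive integers and $T\ge1$, with $R\ge24e^2\lambda\ell^2T$. Outside an event of probability at most $e^{-R/(2\ell)}$, depending only on $W$ and $x,\ell,R,T$, the following holds. Let $H,H'$ be solutions on $B_R(x)$ with no horizontal run of length $\ell$ in this box up to time $T$. If $H\le H'$ on $B_R(x)$ at time $0$, then $H(x,t)\le H'(x,t)$ for all $t\le T$.
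\end{lem}

\begin{proof}
Suppose that $H$ jumps by $2\eps$ at $(y,r)$ and that there is no ring at $(y,r)$. By \eqref{eq:rule}, $H$ also jumps by $2\eps$ at $(y-e_1,r)$, and $H(y-e_1,r^-)=H(y,r^-)+\eps$. Iterating, we follow a run. So every jump at $(y,r)$ is accompanied by a ring at time $r$ at some site $y-je_1$ with $0\le j<\ell$.

Now let $y+[-2\ell,0]\times[-1,1]\subset B_R(x)$, and let $r\in(0,T]$ be the first time at which $H>H'$ at $y$. One of the two solutions jumps at $(y,r)$, so there is a ring at $(z,r)$ with $z=y-je_1$, $0\le j<\ell$. Neither solution jumps at $(z-e_1,r)$, since this would require a second ring at time $r$. If $H\le H'$ held on $y+[-\ell,0]\times[-1,1]$ at time $r^-$, then Lemma \ref{lem:mono}, applied at $z,z+e_1,\dots,y$ in turn, would give $H(y,r)\le H'(y,r)$. Therefore some site of this rectangle has a violation before time $r$.

Starting from a violation at $x$, we can repeat this step $m=\lfloor R/\ell\rfloor-1\ge R/(2\ell)$ times. This produces $m$ rings with strictly decreasing times in $(0,T]$. Given the previous ones, each ring has at most $12\ell$ possible positions. The expected number of such sequences is at most $(12\ell\lambda T)^m/m!\le e^{-m}$.
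\end{proof}

\begin{proof}[Proof of Theorem \ref{th:plane}: construction]
Fix $W$ such that \eqref{eq:Zas} holds for all rational $\delta$, and such that, for each integer $T$ and all large $n$, the conclusion of Lemma \ref{lem:weak} holds for all $x\in B_n$ with $R=n$ and $\ell=\lceil n^{1/3}\rceil$. Almost every $W$ has these properties.

Let $h\in\Omega_*$, with $\delta$ rational. By \eqref{eq:growth}, up to time $T$ all the processes $H^{(n')}$ differ from $h$ by $O(n^{1/4})$ on $B_{2n}$. If one of them has a horizontal run of length $m$ in this box, then $m\le(1-\delta)m+O(n^{1/4})$. So $m<n^{1/3}$ for large $n$. By Lemma \ref{lem:weak}, the processes $H^{(n')}$ with $n'\ge2n$ then coincide on $B_n\times[0,T]$.

The limit $H$ is a solution on $\Z^2$ and satisfies \eqref{eq:growth}. In particular $H(\cdot,t)\in\Omega_*$. The same argument shows that $H$ is the only solution started from $h$ such that $\sup_{t\le T}|H(x,t)-h(x)|=O((1+|x|)^{1/4})$ for each $T$. Hence, for fixed $s$, restarting from $H(\cdot,s)$ with the rings after time $s$ almost surely reproduces $H$. This gives the Markov property. Stationarity is proved in Section \ref{sec:statplane}.
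\end{proof}

\section{Stationary states}\label{sec:stat}

\subsection{Concentration of the Gibbs measures}

The next lemma is the standard martingale estimate for monotone Lipschitz height functions; see \cite{CEP,LaTa}.

\begin{lem}\label{lem:azuma}
Let $\pi=\pi_{N,k}$ and $\rho=k/N$, or let $\pi\in\G(\rho)$. For $x\ne y$ and $z>0$,
\begin{equation}\label{eq:azuma}
\pi\big(|h(y)-h(x)-\rho\cdot(y-x)|\ge z\big)\le2e^{-z^2/(2|y-x|)}.
\end{equation}
If $|\rho_1|\le1-2\delta$, then $\pi(K_\delta(h,x)\ge z)\le C_\delta e^{-\delta z}$.
\end{lem}

\begin{proof}
It suffices to treat the torus, with $x=0$. By translation invariance, $h(y)$ has mean $\rho\cdot y$. The function $(p,q)\mapsto|p-q|$ is submodular, so \eqref{eq:w} and \eqref{eq:A} give $w(h\vee h')w(h\wedge h')\ge w(h)w(h')$. By Holley's inequality \cite{Hol} (see \cite{AhD} for measures that are not strictly positive), the measure with weights $w$, conditioned on the heights on a non-empty set, is stochastically increasing in these heights.

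Reveal $h$ along a shortest path from $0$ to $y$. At each step there are at most two possible outcomes, and they differ by $2$ at the new site. The higher set of revealed values lies between the lower one and the lower one plus $2$. So the two conditional expectations of $h(y)$ differ by at most $2$, and the Azuma-Hoeffding inequality gives \eqref{eq:azuma}. The last claim follows by summing $2e^{-(\delta m+z)^2/(2m)}\le2e^{-\delta z-\delta^2m/2}$ over $m\ge1$.
\end{proof}

\subsection{Stationarity in the plane}\label{sec:statplane}

As in \cite{T}, we deduce stationarity by approximation from the torus.

\begin{proof}[Proof of Theorem \ref{th:plane}: stationarity]
Let $\pi_{N,k}\to\pi\in\G(\rho)$ along a subsequence, and choose $\delta$ with $|\rho_1|<1-2\delta$. Lemma \ref{lem:azuma} and Borel-Cantelli give $\pi(\Omega_*)=1$.

Fix $t$. Sample $h$ from $\pi_{N,k}$, and let $H^{\rm per}$ be the chain on the torus driven by the rings of $W$ in $[-N/2,N/2)^2$. Take $N>4n$. By Lemmas \ref{lem:growth} and \ref{lem:azuma}, with probability tending to $1$ as $n\to\infty$, uniformly in $N$, neither $H^{\rm per}$ nor $H^{(2n)}$ has a horizontal run of length $\lceil n^{1/3}\rceil$ in $B_{2n}$ up to time $t\vee 1$. By Lemma \ref{lem:weak}, they coincide on $B_n\times[0,t]$ with probability tending to $1$, again uniformly in $N$.

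The restriction of $H^{(2n)}$ to $B_n$ depends on $h$ only through its values on $B_{2n+1}$. Letting $N\to\infty$ and then $n\to\infty$, we find that $H^{\rm per}(\cdot,t)$ converges in law to $H(\cdot,t)$ started from $\pi$. Stationarity of $\pi$ now follows from \cite[Th. 5]{BB}.
\end{proof}

By \eqref{eq:growth}, \eqref{eq:Ztail} and Lemma \ref{lem:azuma}, the variables $H^{\rm per}(0,t)$ are uniformly integrable. Therefore, along the same subsequence,
\begin{equation}\label{eq:vpi}
J_{N,k}\to v_\pi,\qquad\text{where}\quad\E_\pi[H(0,t)]=v_\pi t\quad\text{for all }t.
\end{equation}

\subsection{Hydrodynamic limit for linear profiles}

By a \emph{stationary process of slope $\rho$} we mean $H(\cdot,\cdot;h,W)$, where $h$ is independent of $W$ and has law $\pi\in\G(\rho)$. In this section $|\rho_1|\le1-2\delta$, and all constants are uniform in $\rho$ and $\pi$ for fixed $\delta$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-p})$ for every $p$. We set
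\[
\ell:=\lceil\log^3n\rceil .
\]

\begin{lem}\label{lem:reg}
For a stationary process, w.o.p., for all $x,y\in B_{4n}$ and $t\le n$,
\begin{gather}
|H(x,t)-H(x,\lfloor t\rfloor)|\le2\log^2n,\label{eq:regt}\\
|H(y,t)-H(x,t)-\rho\cdot(y-x)|\le\sqrt{|y-x|}\,\log n+4\log^2n.\label{eq:regx}
\end{gather}
In particular, w.o.p. there is no horizontal run of length $\ell$ in $B_{4n}$ up to time $n$. The same holds for vertical runs if $|\rho_2|\le1-2\delta$.
\end{lem}

\begin{proof}
Apply \eqref{eq:growth} to the process restarted at each integer time. The two terms on the right are w.o.p. at most $\log^2n$, which gives \eqref{eq:regt}. At integer times, \eqref{eq:regx} holds without its last term, by \eqref{eq:azuma}. It extends to all times by \eqref{eq:regt}. Finally, the length $m$ of a run satisfies $2\delta m\le\sqrt m\log n+4\log^2n$, so $m=O(\log^2n)$.
\end{proof}

\begin{prop}\label{prop:linear}
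The number $v_\pi$ is the same for all $\pi\in\G(\rho)$. Denote it by $v(\rho)$. The function $v$ is continuous on $\Sl$, and a stationary process of slope $\rho$ satisfies, w.o.p.,
\begin{equation}\label{eq:linear}
\sup_{x\in B_{4n},\ t\le n}|H(x,t)-\rho\cdot x-v(\rho)t|\le n^{2/3}.
\end{equation}
\end{prop}

\begin{proof}
Write $X(x,t):=H(x,t)-H(x,0)$ and $t_n:=\lfloor n/\log^7n\rfloor$. Lemmas \ref{lem:growth} and \ref{lem:azuma} give $\E X(x,t)^2\le C(1+t)^2$. So events of the exceptional kind above do not affect our estimates of expectations.

\emph{Step 1: coupling.} Let $H,H'$ be stationary processes of slopes $\rho,\rho'$ whose rings agree on $B_n(x)\subset B_{4n}$. By \eqref{eq:regx}, w.o.p. the initial profiles, both recentered at $x$, differ on this box by at most $C(n|\rho-\rho'|+\sqrt n\log n)$. Both processes have short runs. Apply Lemma \ref{lem:weak} in both directions with $R=n$ and $T=t_n$, after adding suitable even constants. We get, w.o.p.,
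\begin{equation}\label{eq:couple}
\sup_{t\le t_n}|X(x,t)-X'(x,t)|\le C\big(n|\rho-\rho'|+\sqrt n\log n\big).
\end{equation}
Taking expectations at time $t_n$, we obtain for all large $n$
\[
|v_\pi-v_{\pi'}|\le C\log^7n\,\big(|\rho-\rho'|+n^{-1/2}\log n\big).
\]
This proves that $v(\rho)$ is well defined and continuous.

\emph{Step 2: concentration.} Let $(h,W)$ and $(h',W')$ be independent copies, generating stationary processes $H$ and $H'$ of slope $\rho$. Let $H''$ start from $h$ and use the rings of $W$ in $\{x_1\le n\}$ and those of $W'$ elsewhere. It is stationary as well. Put $x^*=3ne_1$ and fix $t\le t_n$. W.o.p., consecutive terms in the list
\[
X(0,t),\quad X''(0,t),\quad X''(x^*,t),\quad X'(x^*,t)
\]
differ by at most $C\sqrt n\log n$. This follows from \eqref{eq:couple} for the first and last pairs, and from \eqref{eq:regx} for the middle pair.

The first and last terms are independent and have the same law. By the symmetrization inequality, $X(0,t)$ is w.o.p. within $C\sqrt n\log n$ of its median. The moment bound lets us replace the median by the mean $v(\rho)t$.

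Any integer $t\le n$ is a sum of $O(\log^7n)$ integers not exceeding $t_n$. By stationarity and a union bound, w.o.p. $|X(0,t)-v(\rho)t|\le C\sqrt n\log^8n$ for all such $t$. Lemma \ref{lem:reg} extends this to \eqref{eq:linear}.
\end{proof}

Together with \eqref{eq:vpi} and compactness, this proves the first assertion of Theorem \ref{th:speed}. The map $h\mapsto-h$ preserves the weights and exchanges the signs of the moves, so $v$ is odd. If $\rho_2=\pm1$, then under $\pi\in\G(\rho)$ the height is monotone along each column. No move is allowed, and $v(\rho)=0$. This proves item (1).

\section{Identification of the limit}\label{sec:ident}

We work under the assumptions of Theorem \ref{th:hydro}. Let $H_L:=H(\cdot,\cdot;h_L,W)$ and $u_L(x,t):=L^{-1}H_L(\lfloor Lx\rfloor,Lt)$.

\subsection{Properties of limit points}

Following \cite{BS}, we use the upper relaxed limit
\[
\bar u(x,t):=\limsup_{L\to\infty,\ (y,s)\to(x,t)}u_L(y,s).
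\]
It is upper semicontinuous and $1$-Lipschitz in each space coordinate. By \eqref{eq:init}, \eqref{eq:growth} and \eqref{eq:Zas}, almost surely
\begin{equation}\label{eq:ubar}
|\bar u(x,t)-f(x)|\le S_\delta t\qquad\text{for all }x,t.
\end{equation}

Proposition \ref{prop:linear}, Borel-Cantelli and Fubini's theorem give the following for almost every $W$. For every rational $\rho\in\Sl$ there is a solution $H^\rho$, driven by $W$, such that
\begin{equation}\label{eq:Hrho}
L^{-1}H^\rho(\lfloor Lx\rfloor,Lt)\to\psi_\rho(x,t):=\rho\cdot x+v(\rho)t
\end{equation}
locally uniformly. We fix $W$ for which \eqref{eq:ubar}, \eqref{eq:Hrho} and Proposition \ref{prop:loc} hold.

\subsection{Viscosity solution}

\begin{prop}\label{prop:visc}
Let $\varphi$ be $C^1$, and suppose that $\bar u-\varphi$ has a local maximum at $(x,t)$ with $t>0$. Put $p=\nabla\varphi(x,t)$. Then $|p_2|\le1$, and if $|p_1|<1$ we have $\partial_t\varphi(x,t)\le v(p)$.
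\end{prop}

\begin{proof}
The bound on $p_2$ follows from the Lipschitz property. Suppose that $|p_1|<1$ and $q:=\partial_t\varphi(x,t)>v(p)$. By continuity of $v$, there is $\eta>0$ such that $p-2\eta e_1\in\Sl$ and $q-v(p-2\eta e_1)>\eta$. We can then choose a rational $\rho\in\Sl$ with
\[
p_1-\rho_1>\eta,\qquad q-v(\rho)>\eta,\qquad|p_2-\rho_2|<\eta/(4\kappa).
\]
For $0<\theta<t$, consider the compact set
\[
\bar E_\theta:=\big\{(y,s)\in[-\theta,0]\times[-\kappa\theta,\kappa\theta]\times[-\theta,0]:\ y_1=-\theta\text{ or }s=-\theta\big\}.
\]
Let $M:=(\bar u-\psi_\rho)(x,t)$. If $\theta$ is small enough, then for all $(y,s)\in\bar E_\theta$,
\begin{equation}\label{eq:face}
(\bar u-\psi_\rho)(x+y,t+s)\le M+(p-\rho)\cdot y+(q-v(\rho))s+o(\theta)\le M-\eta\theta/2 .
\end{equation}

Take a subsequence of values of $L$ and points $(x_L,t_L)\to(x,t)$ such that $u_L(x_L,t_L)\to\bar u(x,t)$. Let $E_L$ be the set $E$ of Proposition \ref{prop:loc} with top corner $(\lfloor Lx_L\rfloor,Lt_L)$, with $m=n=\lfloor\theta L\rfloor$ and with duration $n$. After rescaling by $1/L$, it converges to $(x,t)+\bar E_\theta$ in Hausdorff distance.

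Choose even integers $d_L$ with $d_L/L\to M-\eta\theta/4$. By \eqref{eq:Hrho}, \eqref{eq:face}, compactness and the definition of $\bar u$, we have $H_L\le H^\rho+d_L$ on $E_L$ for large $L$. Proposition \ref{prop:loc} extends this inequality to the point $(\lfloor Lx_L\rfloor,Lt_L)$. In the limit we get $M\le M-\eta\theta/4$, a contradiction.
\end{proof}

\subsection{Comparison and conclusion}

Proposition \ref{prop:visc} says nothing about test functions with $|p_1|=1$. As in \cite{LT}, this is harmless, because the gradient of $u$ stays in $\Sl_\delta$.

\begin{prop}\label{prop:comp}
We have $\bar u\le u$.
\end{prop}

The proof is in the Appendix.

\begin{proof}[Proof of Theorem \ref{th:hydro}]
The process $-H_L$ starts from $-h_L$ and is driven by $W$ with all signs reversed, which has the same law as $W$. Since $v$ is odd, the viscosity solution with initial datum $-f$ is $-u$. Applying Proposition \ref{prop:comp} to $H_L$ and to $-H_L$, we see that almost surely $u_L(y,s)\to u(x,t)$ as $L\to\infty$ and $(y,s)\to(x,t)$, for every $(x,t)$. This is locally uniform convergence.
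\end{proof}

\section{The drift}\label{sec:drift}

\subsection{Divergence of the speed}

\begin{proof}[Proof of Theorem \ref{th:speed}(2)]
For the upper bound, take $\delta=(1+\rho_1)/2$ and a stationary process of slope $\rho$. Lemmas \ref{lem:growth} and \ref{lem:azuma} give $|v(\rho)|t\le S_\delta t+C_\delta$. Now let $t\to\infty$.

For the lower bound we may assume $|\rho_2|<1$. It suffices to estimate \eqref{eq:J} uniformly in $N$, with $\rho=k/N$ and $\rho_1\le0$. The $j$-th term with $\eps=-$ requires $h(0)-h(-(j+1)e_1)=j+1$. By \eqref{eq:azuma}, these terms contribute at least $-4\Lambda\sum_{m\ge1}e^{-m/2}$.

Call $z$ a \emph{valley} if $h(z+e_2)=h(z-e_2)=h(z)+1$, and let $q$ be the probability that $0$ is a valley. If none of the sites $je_2$ with $|j|<m$ is a valley, then $h$ either increases all the way from $-me_2$ to $0$, or decreases all the way from $0$ to $me_2$. For $m=\lceil5(1-|\rho_2|)^{-2}\rceil$, this has probability at most $4e^{-5/2}<1/2$, by \eqref{eq:azuma}. Hence $q\ge1/(4m)\ge(1-|\rho_2|)^2/24$.

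Suppose that $-(j+1)e_1$ is a valley and that $h$ decreases all the way from this site to $0$. Then $r_+(-je_1,h)=\Lambda$, and the move raises $h(0)$. The height increases along a given horizontal edge with probability $\omega:=(1+\rho_1)/2$. So the terms with $\eps=+$ contribute at least
\[
2\Lambda\sum_{j\ge0}\big(q-(j+1)\omega\big)_+\ge\Lambda q^2/\omega-2\Lambda .
\]
This proves the lower bound.
\end{proof}

\subsection{Strict monotonicity}

Let $H$ be a stationary process of slope $\rho\in(-1,1)^2$. For integers $i$ and $s\ge0$, we modify $H(\cdot,s)$ in the half-plane $\{x_1\ge i\}$ as follows. We set the height at $(x_1,y)$ equal to $H((i-1,y),s)-1$ if $x_1-i$ is even, and to $H((i-1,y),s)$ if $x_1-i$ is odd. The new configuration is in $\Omega_*$, and its column $i$ is as low as column $i-1$ permits. Let $G^{i,s}(\cdot,t)$, $t\ge s$, be its evolution under the rings of $W$. By autonomy and monotonicity, $G^{i,s}=H$ on $\{x_1<i\}$ and $G^{i,s}\le H$ on column $i$.

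\begin{lem}[Loss of memory]\label{lem:forget}
Let $\tau:=\ell^4$, where $\ell=\lceil\log^3n\rceil$. W.o.p., for all integers $i,y\in[-n,n]$ and $s\in[0,n]$,
\[
G^{i,s}((i,y),s+\tau)=H((i,y),s+\tau).
\]
\end{lem}

We first use the lemma to finish the proof of the theorem.

\begin{proof}[Proof of Theorem \ref{th:speed}(3)]
Let $\rho,\rho'\in(-1,1)^2$ with $\rho_1>\rho_1'$ and $\rho_2=\rho_2'$. Suppose that $v(\rho)\ge v(\rho')$. Let $H,H'$ be stationary processes of slopes $\rho,\rho'$, driven by the same $W$. Almost surely, for all large $n$, both satisfy \eqref{eq:linear}, the conclusion of Lemma \ref{lem:forget} holds for $H$, and Proposition \ref{prop:loc} applies with size parameter $\tau$ throughout $B_n\times[0,n]$. Fix such an $n$.

Let $d$ be the smallest even integer larger than $(v(\rho)-v(\rho'))n+2n^{2/3}$, and let $I:=\lfloor n^{3/4}\rfloor$. We claim that, for $0\le i\le I$,
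\begin{equation}\label{eq:induct}
H((i,y),t)\le H'((i,y),t)+d\qquad\text{for }|y|\le n-2i\kappa\tau,\ \ i\tau\le t\le n .
\end{equation}
For $i=0$ this follows from \eqref{eq:linear}.

Assume \eqref{eq:induct} for $i-1$, and let $s\in[(i-1)\tau,n-\tau]$ be an integer. For $|y|\le n-2(i-1)\kappa\tau$, we have $G^{i,s}\le H'+d$ at $(i-1,y)$ during $[s,n]$. The same inequality holds at $(i,y)$ at time $s$, because there $G^{i,s}$ takes its lowest possible value. Apply Proposition \ref{prop:loc} with $m=1$, size $\tau$ and duration $\tau$. It gives $G^{i,s}\le H'+d$ at $((i,y),s+\tau)$ for $|y|\le n-(2i-1)\kappa\tau$. By Lemma \ref{lem:forget}, we may replace $G^{i,s}$ by $H$.

This gives the desired inequality at all integer times in $[i\tau,n]$. A second application of Proposition \ref{prop:loc}, with $m=1$, size $\tau$ and duration at most $1$, gives it at all intermediate times for $|y|\le n-2i\kappa\tau$. This proves \eqref{eq:induct}.

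Since $I\tau=o(n)$, we can take $i=I$, $y=0$ and $t=n$. By \eqref{eq:linear}, we get $(\rho_1-\rho_1')I\le4n^{2/3}+2$, which is false for large $n$.
\end{proof}

Items (1)--(3) show that $v(\cdot,\rho_2)$ is a decreasing bijection from $(-1,1)$ onto $\R$ when $|\rho_2|<1$. If $a=b$, the dynamics is invariant under the reflection $x_2\mapsto-x_2$. Then $v(0,\rho_2)=v(0,-\rho_2)=-v(0,\rho_2)$, so $v(0,\rho_2)=0$. Theorem \ref{th:speed} is thus reduced to Lemma \ref{lem:forget}.

\begin{proof}[Proof of Lemma \ref{lem:forget}]
By translation invariance, stationarity and a union bound, it suffices to treat $i=1$ and $s=y=0$. Let $\xi(y,t):=H((0,y),t)$. Write
\[
H((1,y),t)=\xi(y,t)-1+2\sigma_y(t),\qquad\sigma_y(t)\in\{0,1\},
\]
and define $\sigma^-_y(t)\le\sigma_y(t)$ in the same way from $G^{1,0}$. Let $\mathcal F$ be generated by the initial condition and by all the rings in $\{x_1\le0\}$. By autonomy, $\xi$ is $\mathcal F$-measurable, while the rings of column $1$ are independent of $\mathcal F$. We must bound $\E D(0,\tau)$, where
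\[
D(y,t):=\E[\sigma_y(t)-\sigma^-_y(t)\mid\mathcal F]\in[0,1].
\]

\emph{Step 1: $D$ is dominated by a random walk.} Call a neighbor $y'=y\pm1$ \emph{lower} or \emph{higher} according to the sign of $\xi(y',t)-\xi(y,t)$. The Lipschitz property says that $\sigma_{y'}\ge\sigma_y$ whenever $y'$ is lower. The move $((1,y),+)$ is allowed if and only if $\sigma_y=0$ and $\sigma_{y'}=1$ for all lower neighbors. The move $((1,y),-)$ is allowed if and only if $\sigma_y=1$ and $\sigma_{y'}=0$ for all higher neighbors. By \eqref{eq:rate}, their rates are $\alpha$ and $1/\alpha$, where
\[
\alpha=(c/a)^{\xi(y-1,t)-\xi(y,t)}\,(c/b)^{\xi(y+1,t)-\xi(y,t)} .
\]
Between jumps of $\xi(y,\cdot)$, the drift of $\sigma_y$ is therefore
\begin{equation}\label{eq:drift}
\alpha\Big(\min_{y'\text{ lower}}\sigma_{y'}-\sigma_y\Big)+\frac1\alpha\Big(\max_{y'\text{ higher}}\sigma_{y'}-\sigma_y\Big),
\end{equation}
with $\min\emptyset=1$ and $\max\emptyset=0$. The same formula holds for $\sigma^-$.

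Suppose that one neighbor is lower and the other is higher. In both possible arrangements, \eqref{eq:drift} equals
\[
(\mathcal A\sigma)_y:=\frac ab(\sigma_{y-1}-\sigma_y)+\frac ba(\sigma_{y+1}-\sigma_y).
\]
Suppose instead that both are higher or both are lower. Then $\alpha=\Lambda$ or $\alpha=1/\Lambda$ respectively, and the drift of $\zeta:=\sigma-\sigma^-\ge0$ at $y$ is at most
\[
\Lambda^{-1}(\zeta_{y-1}+\zeta_{y+1})-(\Lambda+\Lambda^{-1})\zeta_y\le(\mathcal A\zeta)_y .
\]
Here we used $\Lambda\ge\max(a/b,b/a)$. Thus $\partial_tD\le\mathcal AD$ at $y$, at almost every time between jumps of $\xi(y,\cdot)$.

When $\xi(y,\cdot)$ jumps up, \eqref{eq:rule} sets both $\sigma_y$ and $\sigma_y^-$ to $0$. When it jumps down, both are set to $1$. So $D(y,\cdot)$ drops to $0$ at these times.

Let $P_u$ be the transition kernel of the walk with generator $\mathcal A$. Write the differential inequality in integral form, discard the downward jumps, and iterate. Since $D$ is bounded, we obtain
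\begin{equation}\label{eq:walk}
D(y,t)\le\sum_{y'}P_{t-r}(y,y')D(y',r)\qquad(r\le t).
\end{equation}

\emph{Step 2: $\xi$ jumps often.} We claim that w.o.p., for all integers $|y_0|\le\ell^5$ and $0\le t_0\le\tau$, the function $\xi$ has a jump in $[y_0-\ell,y_0+\ell]\times[t_0,t_0+\ell]$.

Apply the description of allowed moves from Step 1 to the columns $-1$ and $0$, in place of $0$ and $1$. If the variable at $y_0$ is $0$, move to a lower neighbor with value $0$ for as long as there is one. At the final site, an upward move is allowed. If the variable at $y_0$ is $1$, move to higher neighbors with value $1$ and end at a site where a downward move is allowed. In both cases we have followed a vertical run of column $-1$.

By Lemma \ref{lem:reg}, with $\delta$ small enough, such runs are w.o.p. shorter than $\ell$ at all relevant times. While this is so, accepted rings occur in $\{0\}\times[y_0-\ell,y_0+\ell]$ with intensity at least $1/\Lambda$. The probability that this intensity bound holds throughout $[t_0,t_0+\ell]$ and that no ring is accepted is at most $e^{-\ell/\Lambda}$. The claim follows.

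\emph{Step 3: contraction.} We work on the event of Step 2, which is $\mathcal F$-measurable. Let $\mu:=b/a-a/b$ be the mean velocity of the walk. Choose $C_1$ so large that, in any time $u\le\ell^2$, the walk moves by more than $C_1\ell^2$ with probability at most $e^{-\ell^2}$. For $0\le j\le\ell^2$, put
\[
M_j:=\sup\big\{D(y,t):\ j\ell^2\le t\le\tau,\ |y|\le C_1\ell^2(\ell^2-j)\big\}.
\]
Let $(y,t)$ be in the range defining $M_{j+1}$. By Step 2, $\xi$ has a jump at some $(y^*,r)$ with
\[
\ell^2-\ell-1\le t-r\le\ell^2,\qquad|y^*-y-\mu\ell^2|\le\ell+1 .
\]
Then $D(y^*,r)=0$, and the local central limit theorem gives $P_{t-r}(y,y^*)\ge1/(C\ell)$. By \eqref{eq:walk},
\[
M_{j+1}\le\Big(1-\frac1{C\ell}\Big)M_j+e^{-\ell^2}.
\]
After $\ell^2$ iterations, $D(0,\tau)\le e^{-\ell/C}+\ell^2e^{-\ell^2}$. This is $O(n^{-p})$ for every $p$, which proves the lemma.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:comp}}

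We use doubling of variables \cite{Bar}, keeping track of the slopes of the test functions as in \cite[App. A]{LT}. Here $\|\cdot\|$ is the Euclidean norm.

Suppose that $\bar u>u$ at some point $(x_0,t_0)$, and fix $T>t_0$. For $\alpha,\beta,\eta>0$, $t\in[0,T)$ and $s\ge0$, let
\[
\Phi(x,t,y,s):=\bar u(x,t)-u(y,s)-\frac{\|x-y\|^2+|t-s|^2}{2\alpha}-\beta\sqrt{1+\|x\|^2}-\frac{\eta}{T-t}.
\]
Evaluating at $(x_0,t_0,x_0,t_0)$, we can fix $\eta>0$ and $m>0$ such that $\sup\Phi\ge m$ for all $\alpha$ and all small $\beta$. By \eqref{eq:ubar} and the Lipschitz continuity of $u$,
\begin{equation}\label{eq:app}
\bar u(x,t)-u(y,s)\le C\big(t+\|x-y\|+|t-s|\big).
\end{equation}
Since $\Phi$ is upper semicontinuous, it attains its supremum at some point $(\bar x,\bar t,\bar y,\bar s)$.

Comparing with the value at $(\bar x,\bar t,\bar x,\bar t)$ gives $\|\bar x-\bar y\|+|\bar t-\bar s|\le C\alpha$. Then \eqref{eq:app} yields $m\le C(\bar t+\alpha)$. So $\bar t>0$ and $\bar s>0$ if $\alpha$ is small. Put $p:=(\bar x-\bar y)/\alpha$ and $q:=(\bar t-\bar s)/\alpha$.

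Freezing $(\bar x,\bar t)$, we obtain a smooth function that touches $u$ from below at $(\bar y,\bar s)$, with gradient $p$ and time derivative $q$. By Remark \ref{rem:visc}, $p\in\Sl_\delta$ and
\[
q\ge v(p).
\]
Freezing $(\bar y,\bar s)$, we obtain a smooth function that touches $\bar u$ from above at $(\bar x,\bar t)$. Its gradient $p'$ satisfies $\|p'-p\|\le\beta$, and its time derivative is at least $q+\eta/T^2$. If $\beta<\delta/2$, Proposition \ref{prop:visc} gives $p'\in\Sl_{\delta/2}$ and
\[
q+\eta/T^2\le v(p').
\]
Hence $\eta/T^2\le v(p')-v(p)$. Since $v$ is uniformly continuous on $\Sl_{\delta/2}$, this is impossible for small $\beta$. \qed

\end{document}
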